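# The analytic dimension of metric manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kleiner and Schioppa asked which analytic dimensions are possible for a PI space that is homeomorphic to $\mathbb R^n$, together with all limits of its rescalings. We answer this question: the possible values are $1$ and $2$ if $n=2$, and all positive integers if $n\ge3$. For $n\ge 3$ our examples are Ahlfors $Q$-regular, for any sufficiently large $Q$. We also show that the restriction in dimension two is purely topological. As a consequence, we characterize universally infinitesimally Hilbertian length surfaces without any assumption on their area.

## 1. Introduction

How much does the topology of a metric space constrain its first-order calculus? Lytchak and Soultanis [LS] showed that calculus on a metric surface of locally finite area is governed by its rectifiable subsets. In particular, a length surface of locally finite area is universally infinitesimally Hilbertian exactly when these subsets have Euclidean tangents. For manifolds of arbitrary dimension, the basic problem was posed by Kleiner–Schioppa [KS, Question 1.3] and David–Kleiner [DK, Question 1.1].

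A *PI space* is a complete metric space with a doubling measure and a $(1,p)$-Poincaré inequality for some $p$. By Cheeger [Ch], it is covered up to a null set by charts in which Lipschitz functions are differentiable almost everywhere. The largest chart dimension is the *analytic dimension*. Call a PI space $X$ a *PI $n$-space* if $X$ and all pointed Gromov–Hausdorff limits of its pointed rescalings are homeomorphic to $\mathbb R^n$.

> **Question** [KS]. Let $n\ge2$. What are the possible analytic dimensions of a PI $n$-space? Is there one of analytic dimension $1$ for $n=3$, or even $n=2$? Is there one that is Ahlfors $Q$-regular for large $Q$?

The following was known.

- Carnot groups realize the analytic dimensions $2,\dots,n$.
- For $n=2$, the analytic dimension is at most $2$, and two-dimensional charts are rectifiable [DK]. The same paper asks whether analytic dimension $100$ is possible for $n=3$.
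- There are PI spaces of analytic dimension $1$ and any topological dimension [KS], but they are not manifolds. The manifold case is listed as open, even for $n=2,3$, in [EM].
- Eriksson-Bique and Le Donne [EL] constructed, for $n\ge3$, Ahlfors $Q$-regular examples with $n<Q\le \binom n2+1$, and doubling examples of larger Hausdorff dimension. All have analytic dimension $2$.

**Theorem A.** *For all $n\ge3$ and $N\ge1$ there is $Q_0$ with the following property. For every real $Q\ge Q_0$ there is an Ahlfors $Q$-regular PI $n$-space all of whose charts have dimension $N$. It is linearly contractible and satisfies a $(1,1)$-Poincaré inequality.*

**Theorem B.** *There is a linearly contractible PI $2$-space of analytic dimension $1$ that satisfies a $(1,1)$-Poincaré inequality.*

Together with [DK], these theorems settle the question about analytic dimension.

**Corollary.** *The set of analytic dimensions of PI $n$-spaces is $\{1,2\}$ for $n=2$, and $\{1,2,3,\dots\}$ for every $n\ge3$.*

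Our last theorem shows that the rigidity found in [DK] and [LS] comes from planarity alone. It needs no doubling, no control of blow-ups and no finiteness of area. We use the $p$-weak charts of [ES], which are Cheeger charts when a $(1,p)$-Poincaré inequality and doubling hold. A space is *universally infinitesimally Hilbertian* if $W^{1,2}(X,\mu)$ is a Hilbert space for every Borel measure $\mu$ that is finite on bounded sets.

**Theorem C.** *Let $X$ be a complete separable metric space in which every point has a neighbourhood homeomorphic to a subset of $\mathbb R^2$. Let $\mu$ be a Borel measure, finite on bounded sets, and let $1<p<\infty$.*

1. *Up to a null set, $X$ is covered by countably many $p$-weak charts, all of dimension at most $2$.*
2. *Up to a null set, each two-dimensional chart is a countably $2$-rectifiable set $E$ with $\mu|_E\ll\mathcal H^2$. Its tangent norm is the approximate tangent norm of $E$ in the sense of [AK].*
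3. *If all countably $2$-rectifiable subsets of $X$ have Euclidean approximate tangents $\mathcal H^2$-almost everywhere, then $X$ is universally infinitesimally Hilbertian. If $X$ is a length space, the converse holds.*

We do not determine the best $Q_0$. Nor do we claim that the plane in Theorem B is quasisymmetric to $\mathbb R^2$, a stronger requirement studied in [DE].

The constructions borrow ideas from Laakso's wormholes [La], from [KS], and from the dimension-raising maps of Walsh [Wa] and Ferry–Okun [FO]. Theorem C rests on a quantitative form of Moore's triod theorem [Mo].

## 2. A topological criterion

**Lemma 2.1.** *Let $X$ be a complete doubling metric space and let $\mathbb B\subset\mathbb R^n$ be the closed unit ball. Suppose that for all $x\in X$ and $r>0$ there is an embedding $h:\mathbb B\to X$ with $B(x,r)\subset h(\frac12\mathbb B)$. Suppose that the maps $h:\mathbb B\to(X,d/r)$ and their inverses have a common modulus of continuity. Then $X$ and all limits of its pointed rescalings are linearly contractible and homeomorphic to $\mathbb R^n$.*

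*Proof.* The hypothesis passes to limits by Arzelà–Ascoli, so it suffices to consider $X$. The ball $B(x,r)$ is open in $h(\operatorname{int}\mathbb B)$, so $X$ is an $n$-manifold. By invariance of domain, $h(\operatorname{int}\mathbb B)$ is open in $X$, and its diameter is at most $Cr$. Thus $B(x,r)$ contracts in $B(x,Cr)$, and $X$ is an increasing union of open $n$-cells. Such a union is homeomorphic to $\mathbb R^n$ [Br]. ∎

## 3. Proof of Theorem B

### The metric

Cut $[0,1]^2$ into $30$ columns of equal width.

- In each column over $[\frac15,\frac25]$, make the part $\frac15\le y\le\frac45$ a single tile.
- In each column over $[\frac35,\frac45]$, make the parts $y\le\frac25$ and $y\ge\frac35$ single tiles.

Call these tiles *tall*. Cut the rest of every column into tiles of height $1/300$. Repeat the rule affinely in each tile. By expanding repeatedly with the affine map that takes a fixed interior tile onto the square, we obtain nested tilings of $\mathbb R^2$ indexed by $k\in\mathbb Z$. Tiles of level $k$ have width $30^{-k}$.

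Let $d(p,q)$ be the infimum of the total width of a chain of tiles, of any levels, that joins $p$ to $q$, where consecutive tiles intersect. The coordinate $x$ is $1$-Lipschitz for $d$, and horizontal lines are isometrically embedded. We use Lebesgue measure.

Intersecting tiles of the same level have comparable heights. Suppose first that they lie in one column. After their ancestors separate, one line of ancestors takes top children and the other takes bottom children in the same columns. The rule is symmetric under $y\mapsto1-y$, so the ratio of heights is at most $300$. Suppose next that they lie in adjacent columns. After their columns separate, both lines of ancestors use only outermost columns, which contain no tall tiles. So the ratio is at most $300^2$.

We now bound $d$ from below. Define $F:[0,1]^2\to[0,1]$ as follows.

- For $x\in\{0,1\}$, put $F=y$.
- For $x\in[\frac15,\frac25]$, put $F=\frac12$ on the tall tiles and $F=y$ at $y=0,1$. Interpolate linearly in $y$.
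- For $x\in[\frac35,\frac45]$, put $F=0$ on the lower tall tiles and $F=1$ on the upper ones. Interpolate linearly in $y$.

For the remaining $x$, interpolate linearly in $x$. Then $F$ is $5$-Lipschitz in each variable, is constant on each tall tile, and equals $y$ on the boundary.

Let $Y:[0,1]^2\to[0,1]$ be continuous, with $Y=y$ on the boundary. Define a continuous function $Y_k$ on $\mathbb R^2$ by
$$Y_k(x,y)=c+hY\Big(\frac{x-a}w,\frac{y-c}h\Big)$$
on each level-$k$ tile $[a,a+w]\times[c,c+h]$. The operator $Y\mapsto F(x,Y_1)$ contracts the uniform distance by the factor $5/300$. Let $Y$ be its fixed point. The largest oscillation $\omega_j$ of $Y$ on a level-$j$ tile satisfies $\omega_j\le5\cdot30^{-j}+\omega_{j-1}/60$. Hence
$$\omega_j\le10\cdot30^{-j}.\tag{3.1}$$

Let $R$ be a level-$k$ tile of width $w$ and height $h$. Enlarge it by $w$ on the left and right, and by $h/300$ at the top and bottom, to get an open rectangle $R^*$. Let $U(R)$ be the union of the level-$k$ tiles that meet $R^*$. Each of them meets $R$ or one of its two vertical neighbours. So they have comparable heights, and their number is bounded.

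Take a cutoff $\eta$ that equals $1$ on $R$, vanishes outside $R^*$, and is $C$-Lipschitz in the coordinates $(x/w,y/h)$. The map $(x,Y_k)$ preserves each level-$k$ tile. Thus $w\,\eta(x,Y_k)$ equals $w$ on $R$ and vanishes outside $U(R)$. By (3.1), its oscillation on any tile is at most $C$ times the width of that tile. It is therefore $C$-Lipschitz for $d$, and
$$B(p,cw)\subset U(R)\subset B(p,Cw)\qquad(p\in R).\tag{3.2}$$

From one level to the next, heights shrink by a factor between $1/300$ and $3/5$. With (3.2), this shows that $d$ is a proper metric inducing the usual topology and that Lebesgue measure is doubling. It also shows that affine parametrizations of bounded enlargements of tiles give the embeddings required in Lemma 2.1.

### The Poincaré inequality

Let $u$ be Lipschitz for $d$, and put $O(R)=\inf_c\int_R|u-c|$. We claim that for every tile $R$ of width $w$,
$$O(R)\le16\,w\int_R|\partial_xu|+15\sum_{R'\text{ child of }R}O(R').\tag{3.3}$$

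By scaling, we may take $R=[0,1]^2$. Put $\bar u(y)=\int_0^1u\,dx$ and $G=\int_R|\partial_xu|$, so that $\int_R|u-\bar u|\le G$. For each of the three vertical ranges $J$ of tall tiles, put $O_J=\inf_c\int_J|\bar u-c|$. The tall tiles with range $J$ have total width $\frac15$, so
$$\sum_JO_J\le5\Big(G+\sum_{R'}O(R')\Big).$$
The three ranges cover $[0,1]$, and consecutive ones overlap in length $\frac15$. Hence $\inf_c\int_0^1|\bar u-c|\le3\sum_JO_J$. This proves (3.3).

Iterate (3.3). The remainder after $j$ steps is at most $15^j30^{-j}w\operatorname{Lip}(u)|R|$, which tends to zero. Therefore
$$O(R)\le32\,w\int_R|\partial_xu|.\tag{3.4}$$

Next we compare the means of $u$ on neighbouring tiles. Suppose $R$ lies directly below $S$. Let $R_j$ be the union of the descendants of $R$ obtained by taking an upper tall child over $[\frac35,\frac45]$ a total of $j$ times. Define $S_j$ in the same way, using lower tall children. Then $|R_j|=(2/25)^j|R|$, and (3.4) gives
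$$|u_{R_j}-u_{R_{j+1}}|\le C\Big(\frac{25}{60}\Big)^j\frac w{|R|}\int_R|\partial_xu|.$$
The same holds for $S_j$, and $u_{R_j}-u_{S_j}\to0$ by continuity. Thus
$$|R|\,|u_R-u_S|\le Cw\int_{R\cup S}|\partial_xu|.$$
This bound also holds for horizontal neighbours that share a definite proportion of their vertical sides, by (3.4) and integration along horizontal lines. These two kinds of adjacency connect the tiles of $U(R)$. By (3.2), every ball $B$ of radius $r$ therefore satisfies
$$\int_B|u-u_B|\le Cr\int_{CB}|\partial_xu|.\tag{3.5}$$
Every upper gradient of $u$ dominates $|\partial_xu|$ almost everywhere, so this is a $(1,1)$-Poincaré inequality.

Finally, let $p$ be a Lebesgue point of $\partial_xu$ for $d$-balls. Apply (3.5) to $u-\partial_xu(p)\,x$. Its mean oscillation on $B(p,r)$ is $o(r)$. Since it is Lipschitz and the measure is doubling, its oscillation is also $o(r)$. So $x$ is a global chart. ∎

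## 4. Networks

We turn to Theorem A and fix $n\ge3$ and $N\ge1$. At each scale we shall construct a graph that carries $N$ measure-preserving flows, and a triangulated $n$-manifold in which this graph is coarsely dense. The main requirement is that a path which makes no progress in the $N$ flow directions moves very slowly when seen at the previous scale. This section achieves that for graphs, and Section 5 achieves it for manifolds.

In Sections 4 and 5, $C$ denotes a *universal* constant, meaning one that depends only on $n$ and $N$.

A *network* is a set $V$ with a map $\varphi:V\to\mathbb Z^N$ and, for each $i\le N$, a family of *$i$-ports*. An $i$-port is a pair $(I,O)$ of subsets of $V$ such that $|I|=|O|\in\{1,2\}$ and $\varphi(w)=\varphi(v)+e_i$ for all $v\in I$, $w\in O$. For each $i$, the sets $I$ must partition $V$, and so must the sets $O$. A port is *simple* if $|I|=1$.

We make $V$ a graph, of degree at most $4N$, by joining all of $I$ to all of $O$ in each port. A *steering* is a tuple of permutations $\sigma_i$ of $V$ with $\sigma_i(I)=O$ for every $i$-port. Every edge is used by some steering.

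We also use the metric graph $|V|$ in which each port is a point, joined to its members by segments of length $\frac12$. The network $\mathbb Z^N$ gives the usual grid $|\mathbb Z^N|\subset\mathbb R^N$.

A *template of ratio $m$* consists of:

- a network $\mathcal A$ with simple ports;
- a port-preserving action of $\mathbb Z^N$ on $\mathcal A$ with finitely many orbits, such that $\varphi(\alpha\cdot a)=\varphi(a)+m\alpha$;
- an equivariant map $a\mapsto[a]\in\mathbb Z^N$ that sends adjacent vertices to equal or adjacent points.

Given a network $V$, put
$$\mathcal A(V)=\{(v,a):\varphi(v)=[a]\},\qquad\varphi(v,a)=\varphi(a),$$
and call $v$ the *parent* of $(v,a)$. An $i$-edge $a\to a'$ of $\mathcal A$ gives $i$-ports of $\mathcal A(V)$ as follows. If $[a]=[a']$, it gives the simple ports $(v,a)\to(v,a')$. Otherwise, each port of $V$ over the segment from $[a]$ to $[a']$ has a side $S$ over $[a]$ and a side $S'$ over $[a']$, and gives the port $(S\times\{a\},S'\times\{a'\})$.

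All vertices of $V$ have the same number of children. A steering of $V$ induces a steering of $\mathcal A(V)$, under which parents stay fixed or move by some $\sigma_j^{\pm1}$.

The simplest template is the subdivision $\mathcal S_s=\mathbb Z^N$ of ratio $s$, with $[z]=\lfloor z/s\rfloor$. It allows a path to circle a corner of the grid and travel quickly through $V$. The next template prevents this.

**Lemma 4.1.** *For large $m$ there is a template $\mathcal C_m$ of ratio $m$ with an equivariant map $\operatorname{pos}:\mathcal C_m\to|\mathbb Z^N|$, such that $[a]$ is a lattice point nearest to $\operatorname{pos}(a)$ and:*

1. *$|\varphi/m-\operatorname{pos}|\le C$.*
2. *Positions are $C/m$-dense, and adjacent vertices have positions at most $C/m$ apart.*
3. *If $m\ge m_0(R)$, then along any path of at most $m^{3/2}$ edges on which $\operatorname{osc}\varphi\le R$, the positions form a set of diameter less than $\frac12$.*

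*Proof.* For $z,\alpha\in\mathbb Z^N$, put
$$\chi_\alpha(z)=\prod_l(m-|z_l-m\alpha_l|)_+,\qquad\ell_\alpha(z)=\prod_l(2m-|z_l-m\alpha_l|)_+.$$
Then $\sum_\alpha\chi_\alpha=m^N$, and $\sum_\alpha\ell_\alpha$ is constant.

A *belt* is a pair $(\alpha,\beta)$ with $|\alpha-\beta|_\infty\le3$. Choose a shortest grid path from $\alpha$ to $\beta$ for each belt, equivariantly. The vertices with $\varphi=z$ are the *slots* $(\alpha,\beta,j)$, where $(\alpha,\beta)$ is a belt and $0\le j<m^N\ell_\alpha(z)$. The position of a slot is the point at fraction $\min\{1,2j/m^{2N}\}$ of the chosen path. This gives (1) and the density in (2).

We must match the slots over $z$ with those over $z+e_i$. Put
$$\delta_\alpha=\ell_\alpha(z+e_i)-\ell_\alpha(z),\qquad J_{\alpha\beta}=7^N\chi_\alpha(z)\delta_\beta,\qquad\omega_{\alpha\beta}=m^N\delta_\alpha+J_{\alpha\beta}.$$
Both $|J_{\alpha\beta}|$ and $|\omega_{\alpha\beta}|$ are at most $Cm^{2N-1}$. In each belt, send $j$ to $j+\omega_{\alpha\beta}$ whenever that slot exists.

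At the lower end of the belt this leaves an excess $-\omega_{\alpha\beta}$ of unmatched sources over unmatched targets. These slots lie within $C/m$ of $\alpha$. At the upper end the excess is $J_{\alpha\beta}$. If $J_{\alpha\beta}\ne0$, the belt has at least $m^{2N}$ slots over both $z$ and $z+e_i$, so these slots lie at $\beta$.

If $\chi_\alpha(z)\delta_\beta\ne0$, then $(\alpha,\beta)$ is a belt. The total excess at a lattice point $\gamma$ is therefore
$$\sum_\alpha J_{\alpha\gamma}-\sum_{|\beta-\gamma|_\infty\le3}\omega_{\gamma\beta}=7^Nm^N\delta_\gamma-7^Nm^N\delta_\gamma-7^N\chi_\gamma(z)\sum_\beta\delta_\beta=0.$$
So we can match the remaining slots at each $\gamma$, equivariantly. Call these edges *transfers*. This defines the network and proves (2).

For (3), first consider a path without transfers that starts over $z_0$. Each increment of $j$ equals the increment of the function $m^N\ell_\alpha+7^N\chi_\alpha(z_0)\ell_\beta$, up to an error $CRm^{2N-2}$. So $j$ varies by at most
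$$CRm^{2N-1}+CRm^{2N-2}m^{3/2},$$
and the position varies by at most $CRm^{-1/2}$. Transfers occur within $C/m$ of lattice points. For large $m$, all transfers on a path as in (3) therefore occur near the same lattice point, and (3) follows. ∎

Fix a large universal integer $s$, to be specified in Section 6. Put
$$V'=\mathcal S_2(\mathcal C_m(\mathcal S_s(V))),\qquad\lambda=2sm,\qquad\Lambda=m^{3/2}.$$
From now on, the parent of $v\in V'$ means its ancestor in $V$. The network $V'$ has these properties.

- **(V1)** $|\varphi(v)-\lambda\varphi(\operatorname{parent}v)|\le C\lambda$.
- **(V2)** There is a map $\operatorname{pos}:V'\to|V|$ with $C/m$-dense image. It sends each vertex into the star of its parent, and sends adjacent vertices at most $C/m$ apart.
- **(V3)** If $m\ge m_0(R)$, then along any path of at most $\Lambda$ edges with $\operatorname{osc}\varphi\le R$, all parents belong to a single port.
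- **(V4)** If $\varphi_1(v)$ is even, the outgoing $1$-port of $v$ is simple.

For (V2), lift the positions in Lemma 4.1 to $|\mathcal S_s(V)|$ and collapse each subdivision box to its parent. For (V3), note that the positions cross at most one midpoint of the grid, and that each vertex belongs to at most one port over that midpoint. Property (V4) comes from $\mathcal S_2$.

## 5. Building a manifold around a network

A *$D$-scaffold* consists of a connected combinatorial $n$-manifold $M$ without boundary, a network $V$, a map $\iota$ from $V$ to the vertices of $M$, and a map $f:M\to\mathbb R^N$. Let $\rho$ be the path metric on $M$ in which simplices are regular with unit edges. We require:

- **(S1)** Each $j$-simplex lies in at most $D^{n-j}$ simplices of dimension $n$.
- **(S2)** The map $\iota$ is at most $D$-to-one, has $D$-dense image, and sends adjacent vertices at most $D$ apart.
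- **(S3)** The map $f$ is $D$-Lipschitz, and $|f\circ\iota-\varphi|\le D$.

For large $D$, an example is $V=\mathbb Z^N$ in the $\mathbb Z^N$-cover of the connected sum of $N$ copies of $S^1\times S^{n-1}$.

**Proposition 5.1.** *There are universal constants $D$ and $b$, with $D$ large enough for this example, such that the following holds. Let $A\ge1$, let $m$ be large in terms of $A$, and let the integer $q$ be large in terms of $A$ and $m$. Then there is $L$ such that every $D$-scaffold has a refinement. This is a $D$-scaffold on the same topological space, with data $\rho^+,V^+,\iota^+,f^+$, such that:*

- ***(R1)** $V^+=V'\times T$, where $|T|=q$, and $\varphi(v,t)=\varphi(v)+\tau(t)$ for some $\tau:T\to\mathbb Z^N$. The ports are those of the copies $V'\times\{t\}$, with some pairs of simple ports merged.*
- ***(R2)** $2\rho\le\rho^+\le L\rho$ and $|f^+-\lambda f|\le b\lambda$. If $v\in V'$ has parent $v_0$, then $\rho(\iota^+(v,t),\iota v_0)\le b$ and $|\varphi(v,t)-\lambda\varphi(v_0)|\le b\lambda$.*
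- ***(R3)** A path of $\rho^+$-length at most $A\lambda$ on which $\operatorname{osc}f^+\le A$ has $\rho$-diameter at most $b$.*
- ***(R4)** Two elements of $V^+$ whose images have $\rho^+$-distance $r$ are joined in $V^+$ by a path of at most $L(r+1)$ edges.*

In this section, *bounded* means bounded independently of the scaffold, but possibly in terms of $A,m,q$. We write $C(D)$ for a constant that depends only on $n,N,D$. The universal constants $C$ below do not depend on $D$, which is chosen larger than all the relevant ones.

### Tools from piecewise linear topology

*Edgewise subdivision* [EG] by a factor $h$ orders the vertices and cuts each simplex along the hyperplanes on which a sum of consecutive barycentric coordinates lies in $h^{-1}\mathbb Z$. The new simplices have finitely many shapes. This operation preserves (S1) if $D\ge(n+1)!$. Indeed, let a new simplex $F'$ have its interior in the interior of an old face $F$. Within each old $n$-simplex containing $F$, it lies in at most $(n+1)!$ new ones. If $\dim F'=\dim F$, it lies in exactly one, because every cutting hyperplane containing $F$ supports the old simplex.

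A family of polyhedra divided into pieces has *finite type* if the pieces and the PL gluing maps come from a finite list, and each piece meets a uniformly bounded number of others. Such polyhedra have triangulations that restrict to finitely many triangulations of the model pieces. To see this, colour the pieces with finitely many colours so that equal colours are far apart, and glue in one colour at a time. Each stage needs only finitely many different local subdivisions.

A *tree of balls* is a union $B=\bigcup_{x\in S}B_x$ of PL $n$-balls indexed by a finite tree $S$. Balls with adjacent indices meet in a boundary $(n-1)$-disc, and all other pairs are disjoint.

**Lemma 5.2.** *Let $B$ be a tree of balls from a family of finite type. Let $T$ be a finite tree of degree at most $C$. Let $\theta:S\to T$ be at most $C$-to-one and send adjacent vertices to equal or adjacent vertices. Then there is a PL $n$-ball $P=\bigcup_{t\in T}P_t$ with $\partial P=\partial B$ such that:*

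- *the pieces $P_t$ are connected, and two distinct pieces meet exactly when their indices are adjacent;*
- *$B_x\cap\partial B\subset P_{\theta(x)}$;*
- *the pieces and all gluing maps come from a finite list that depends only on $n$, $C$ and the list for $B$.*

*Proof.* Write the $n$-sphere as a connected sum along $T$, so that its piece $\Omega_t$ is a sphere with $\deg t$ holes. Orient the sphere and $B$. We embed $B$ in the sphere with $B_x\subset\Omega_{\theta(x)}$.

If $x,y$ are adjacent and $\theta(x)\neq\theta(y)$, embed the disc $B_x\cap B_y$ in $\Omega_{\theta(x)}\cap\Omega_{\theta(y)}$. Use disjoint standard positions and match the boundary orientations.

For each $t$, the union of the $B_x$ with $\theta(x)=t$ consists of at most $C$ balls, each with some discs already embedded. For each of these balls, join its embedded discs by a tree in $\Omega_t$. Since $n\ge3$, these trees can be chosen disjoint. Thicken them to disjoint balls that meet $\partial\Omega_t$ in the given discs. By the PL disc theorem [RS, Chapter 3] and coning, the embeddings of the discs extend to homeomorphisms onto the thickened trees. Only finitely many such extension problems occur, and we fix one solution of each.

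Let $P_t$ be the closure of $\Omega_t\setminus B$. It is connected because $n\ge3$. By Newman's theorem [RS, Chapter 3], the closed complement of a PL $n$-ball in a PL $n$-sphere is a PL ball. So $P$ is a ball. ∎

### Proof of Proposition 5.1

**Step 1: embedding $V'$.** Let $K$ be an edgewise subdivision of $M$ with mesh at most $\varepsilon$. The universal constant $\varepsilon$ is chosen in Step 4.

By (S1) and (S2), there is a $C(D)$-Lipschitz map $\kappa$ from $|V|$ onto the dual graph of $K$ that keeps the star of each $v$ within $C(D)$ of $\iota v$. To construct it, let each segment at $v$ tour all simplices near $\iota v$. For $v\in V'$, let $\Delta(v)$ be the $n$-simplex of $K$ nearest to $\kappa(\operatorname{pos}v)$ in the dual graph. For large $m$, (V2) shows that $\Delta$ is onto and that adjacent vertices go to equal or facet-adjacent simplices. The fibres of $\Delta$ have bounded size.

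Since $n\ge3$, the graph $V'$ embeds piecewise linearly in $M$ as follows. The star $\operatorname{St}(v)$, made of the half-edges at $v$, lies in $\Delta(v)$. It meets $\partial\Delta(v)$ only at midpoints of edges that lead to other simplices, and these are interior points of facets.

Finitely many local models suffice for this embedding. So there is $\delta\in(0,1)$, independent of the scaffold, such that stars of distinct non-adjacent vertices are more than $3\delta$ apart, and all stars are at least $\delta$ from the $(n-2)$-skeleton of $K$. A partition of unity gives $g:M\to\mathbb R^N$, with bounded Lipschitz constant, such that
$$|g-\lambda f|\le C(D)\lambda,\qquad|g-\varphi(v)|\le1\ \text{ within distance $\delta$ of }\operatorname{St}(v).\tag{5.1}$$

**Step 2: dividing $M$ into trees.** Subdivide $K$ edgewise by a large factor $h$. Call the new $n$-simplices *cells*, and let $\rho_h$ be the path metric in which they have unit edges. For a simplex $\Delta$ of $K$, let $\Delta^\circ$ be the part where all barycentric coordinates are at least $2/h$. Cells in some $\Delta^\circ$ are *inner*.

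For large $h$, approximate the embedded graph inside the dual graph of the cells. This gives:

- disjoint trees $W_v$ of inner cells of $\Delta(v)$, which approximate $\operatorname{St}(v)$;
- for each edge $e=vw$, a *bridge* near its midpoint. This is a dual path of length at most $C$ from $W_v$ to $W_w$ whose interior cells, if any, are not inner. Different bridges have disjoint interiors.

Inside each $\Delta^\circ$, extend the trees $W_v$ to a spanning forest along shortest dual paths. We obtain trees $T_v\supset W_v$ that partition the inner cells. Root $T_v$ at a cell of $W_v$. The *depth* of a cell is the $\rho_h$-distance from its centre to $\bigcup_vW_v$, rounded up. Choose $h$, independently of the scaffold, so large that:

- **(a)** every cell of $T_v$ of depth at most $\Lambda^2$ lies within $\rho$-distance $\delta$ of $\operatorname{St}(v)$;
- **(b)** every $\rho_h$-ball of radius $\Lambda^2$ has $\rho$-diameter at most $\delta$, and $\operatorname{osc}g\le1$ on it.

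For $x\in T_v$, let $\tau(x)$ be a point of $2\mathbb Z^N$ nearest to $g(x)-\varphi(v)$, where $g$ is evaluated at the centre of $x$. Colour $V'$ with boundedly many colours so that distinct vertices at graph distance at most $\Lambda$ have different colours. The *type* of $v$ consists of its colour and of the rooted tree $T_v$, labelled by $\tau$ and depth. Over all scaffolds, only finitely many types occur.

Form a tree $T$ from a path, called the *spine*, and one labelled tree of each type that occurs, called its *tooth*. Join the root of each tooth to its own spine vertex. Give spine vertices $\tau=0$ and depth $0$. Let the spine have a free tail that is longer than all the rest of $T$. By varying this tail we obtain $|T|=q$ for any large $q$. Let $\theta_v:T_v\to T$ identify $T_v$ with its tooth. Put $V^+=V'\times T$, with $\varphi$ as in (R1).

Let the bridge of $e=vw$ end at $x\in W_v$ and $y\in W_w$. Choose two walks in $T$ of the same length $l_e$, with pauses allowed, that start at $\theta_v(x)$ and $\theta_w(y)$. They first pass through vertices of depth $0$ and reach the free end of the spine at the same time. They then follow the same tour of all of $T$. Since the tail is long, each walk can be chosen to visit each vertex at most $C$ times.

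Attach paths of length $l_e$ to $T_v$ at $x$ and to $T_w$ at $y$, and extend $\theta_v$ and $\theta_w$ along the two walks. After doing this for all edges, we have trees $T_v^+$ and maps $\theta_v:T_v^+\to T$ that are at most $C$-to-one.

**Step 3: surgery.** Let $\mathbb D$ be the $(n-1)$-dimensional cube. A standard regular neighbourhood of the trees $T_v$ and the bridges consists of disjoint balls $B_v\subset\Delta(v)^\circ$ and handles $H_e=\mathbb D\times[0,1]$. Each $B_v$ is a tree of balls, with one piece in each cell of $T_v$.

To each attaching disc of a handle $H_e$ on $B_v$, glue an abstract stack $\mathbb D\times[0,l_e]$ of unit cubes. This gives a tree of balls $B_v^+$ indexed by $T_v^+$. Its boundary is $\partial B_v$ with each attaching disc replaced by the long disc
$$\Sigma_e=(\partial\mathbb D\times[0,l_e])\cup(\mathbb D\times\{l_e\}).$$
Lemma 5.2 gives a ball $P_v=\bigcup_{t\in T}P_{v,t}$ with this boundary. Form $M^+$ from $M$ by replacing every $B_v$ with $P_v$, and every $H_e$ with $\Sigma_e\times[0,1]$.

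The *pieces* of $M^+$ are the sets $P_{v,t}$, the products with $[0,1]$ of the unit rings and the cap of each $\Sigma_e$, and what remains of each cell. The pieces and their gluing maps come from a universal finite list. The altered cells are disjoint from all cells that meet the $(n-2)$-skeleton of $K$, and away from that skeleton each piece meets at most $C$ others.

We can therefore triangulate $M^+$ with at most $C$ simplices per piece, without changing any cell that meets this skeleton. Simplices contained in the skeleton still satisfy (S1). Every other simplex lies in at most $C$ simplices of dimension $n$. So (S1) holds if $D\ge C$. Let $\rho^+$ be the new path metric.

**Step 4: identifying $M^+$ with $M$.** Map $\Sigma_e$ radially onto $\mathbb D$, fixing the boundary, by a $C$-Lipschitz homeomorphism. Take its product with $[0,1]$, and extend over each $P_v$ by coning. This gives a homeomorphism $(M^+,\rho^+)\to(M,\rho_h)$ with bounded bi-Lipschitz constant. It takes $P_v$ to $B_v$ and is $C$-Lipschitz on all other pieces. The same construction with PL maps shows that $M^+$ is a combinatorial manifold.

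Follow this with a homeomorphism of $M$ defined on each simplex $\Delta$ of $K$. It fixes $\partial\Delta$, shrinks $\Delta^\circ$ towards its centre by a homothety of tiny ratio, and interpolates radially in between. The region $\Delta\setminus\Delta^\circ$ has $\rho_h$-width comparable to $1$. So this map is $C\varepsilon$-Lipschitz from $\rho_h$ to $\rho$, and its Lipschitz constant on $\Delta^\circ$ is as small as we wish.

With $\varepsilon$ universally small, the composition is $\frac12$-Lipschitz. Use it to identify $M^+$ with $M$. Then $2\rho\le\rho^+\le L\rho$.

**Step 5: the scaffold axioms and (R2).** Let $\iota^+(v,t)$ be a vertex of $P_{v,t}$. Label each piece by an element of $V^+$:

- $P_{v,t}$ gets the label $(v,t)$;
- the remainder of a cell $x\in T_v$ gets $(v,\theta_vx)$;
- the remainder of any other cell gets the label of a nearest inner cell;
- a piece of $\Sigma_e\times[0,1]$ gets the label of a piece $P_{v,t}$ that it meets.

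Each piece lies within $\rho^+$-distance $C$ of the image of its label. If two pieces meet, their labels are related by at most $C$ *moves* of the following kinds:

- *tree move:* $(v,t)\to(v,t')$, with $t,t'$ adjacent;
- *flow move:* $(v,t)\to(w,t)$, with $v,w$ adjacent;
- *neck move:* $(v,t)\to(w,t')$, with $v,w$ adjacent and $t,t'$ of depth $0$;
- *base move:* $(v,\theta_vx)\to(w,\theta_wy)$, with $x\in T_v$, $y\in T_w$ and $\rho_h(x,y)\le C$.

By (5.1) and (a), we have $|\tau(t)|\le C$ whenever $t$ has depth at most $\Lambda^2$. Together with (b), this shows that each move changes $\varphi$ by at most $C$. Define $f^+$ at a vertex to be $\varphi$ of the label of a piece containing it, and extend affinely. Then (S3) holds with a universal constant.

The common tour in Step 2 shows that $P_{v,t}$ and $P_{w,t}$ are at most $C$ apart for every edge $vw$ and every $t$. So (S2) also holds with a universal constant. Finally, $\iota^+(v,t)\in\Delta(v)$ and $|\tau|\le C(D)\lambda$. With (V1), this proves (R2) for some $b=C(D)$.

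**Step 6: proof of (R3).** A path as in (R3) gives a chain of at most $CA\lambda\le\Lambda$ moves, along which $\operatorname{osc}\varphi\le A+C$. It suffices to show that the simplices $\Delta(v)$ along this chain lie in a set of $\rho$-diameter $C(D)$.

*Suppose some label in the chain has depth $0$.* Each move changes the depth by at most $C$, so all depths are at most $\Lambda^2$. Hence $|\tau|\le C$ throughout. By (a), (b) and the choice of $\delta$, each base move takes $v$ to an equal or adjacent vertex. The first coordinates therefore form a path in $V'$ with $\operatorname{osc}\varphi\le A+C$, and (V3) gives the conclusion.

*Suppose no label has depth $0$.* Then there are no neck moves. Cut the chain at its base moves. On each stretch, $t$ stays in one tooth, and $\operatorname{osc}\tau\le C$ by (b). So (V3) applies to each stretch.

A stretch between two base moves begins at some $(v,\theta_vx)$ and ends at some $(w,\theta_wy)$. The vertices $v$ and $w$ have the same tooth, hence the same colour, and their graph distance is at most $\Lambda$. Thus $v=w$, and $\rho_h(x,y)$ is at most $C$ times the length of the stretch. Consequently all base moves take place within $\rho_h$-distance $C\Lambda$ of one another, and so within $\rho$-distance $1$. This proves (R3), after enlarging $b=C(D)$.

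**Step 7: merging ports.** Let $V''\subset V'$ be a maximal $r$-separated set for the graph distance, where $r$ is a universal constant chosen below. Consider two kinds of pairs in $V^+$, called *links*:

1. $(v,t)$ and $(v,t')$, where $v\in V''$ and $t,t'$ are adjacent.
2. $(v,\theta_vx)$ and $(w,\theta_wy)$, where the inner cells $x\in T_v$ and $y\in T_w$ are joined by a dual path of length at most $C_0$. Here $C_0$ is universal and large enough to pass from $\Delta^\circ$ to the inner cells of a facet-adjacent simplex.

Each element belongs to at most $C$ links, independently of $r$. So we can divide the links into classes $1,\dots,c$, with $c$ universal, such that each class consists of disjoint links of one kind.

Fix a steering of $V'$. For a link of class $j$, choose $z\in\mathbb Z^N$ within $C$ of the $\varphi$-values of its ends, with $z_1\equiv2j\pmod{2c}$. Move both ends by at most $C$ steps of the steering or its inverse, keeping their $T$-coordinates fixed, until $\varphi=z$. Since $\tau$ is even, (V4) shows that the two resulting elements have simple outgoing $1$-ports. Merge these ports if they are distinct.

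No port is used by two links. Two such links would have the same class. They would therefore have distinct ends $(v,t)$ and $(w,t)$, with $v$ and $w$ at graph distance at most $C$. For the first kind this is impossible once $r>C$. For the second kind it is impossible because $v$ and $w$ would have the same tooth.

So we obtain a network as in (R1). The ends of each new edge are at $\rho^+$-distance at most $C$, so (S2) persists. Links of the first kind give paths of bounded length between any two elements of $\{v\}\times T$. Links of the second kind then give paths of bounded length from $(v,t)$ to $(w,t')$ whenever $\Delta(v)$ and $\Delta(w)$ are equal or share a facet. Together with (S1) and (S2), this proves (R4). ∎

## 6. Proof of Theorem A

Put $A=1+4b+2Db$ and fix $m$ large. Each vertex of $V$ has $c_0q$ children in $V^+$, where $c_0$ depends only on $m$ and the universal data. Given a sufficiently large real $Q$, choose for each $k\in\mathbb Z$ one of the two integers $q_k$ nearest to $\lambda^Q/c_0$, in such a way that
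$$\prod_{i\le k<j}c_0q_k\asymp\lambda^{Q(j-i)}\qquad\text{for all }i<j.$$

Start with a $D$-scaffold at level $-j$ and refine repeatedly, using $q_k$ at level $k$. Take as base point the image of a level-$0$ vertex with $\varphi=0$. At each level there are only finitely many possibilities for the combinatorial data in a ball of given radius, and the identifications between consecutive levels are uniformly bi-Lipschitz. Let $j\to\infty$ and pass to a diagonal subsequence.

We obtain scaffolds $(\rho_k,V_k,\iota_k,f_k)$, for $k\in\mathbb Z$, on one topological space $X$, each refining the previous one. From now on, $C$ may depend on all the fixed parameters.

### The metric and the measure

By (R2), the limit $\Phi=\lim_{k\to\infty}\lambda^{-k}f_k$ exists, and $|\Phi-\lambda^{-k}f_k|\le2b\lambda^{-k}$. We shall use the following fact.

> **(∗)** Suppose a path has $\operatorname{osc}\Phi\le\lambda^{-k-1}$ and consists of at most $2\lambda$ subpaths of $\rho_{k+1}$-diameter at most $b$. Then its $\rho_k$-diameter is at most $b$.

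Indeed, any two of its points are joined by a broken $\rho_{k+1}$-geodesic of length at most $2b\lambda$ on which $\operatorname{osc}f_{k+1}\le A$. So (R3) applies.

Call a path *$k$-small* if $\operatorname{osc}\Phi\le\lambda^{-k-1}$ on it and its $\rho_k$-diameter is at most $b$. By (∗), a concatenation of at most $\lambda$ paths that are $(k+1)$-small is $k$-small. Define
$$d(x,y)=\inf\sum_i\lambda^{-k_i},$$
where the infimum is over finite concatenations of $k_i$-small paths from $x$ to $y$. Then $\Phi$ is Lipschitz for $d$. We claim that
$$\rho_k(x,y)\le1\ \Rightarrow\ d(x,y)\le\lambda^{2-k},\qquad d(x,y)<\lambda^{-k}\ \Rightarrow\ \rho_k(x,y)\le5b.\tag{6.1}$$

For the first implication, a $\rho_k$-geodesic of length at most $1$ is $(k-2)$-small, provided $\lambda\ge D+4b$.

For the second, take a concatenation of cost $S<\lambda^{-k}$. Starting at its finest level and descending to $j=k+1$, regroup each maximal run of level-$j$ paths into paths of level $j-1$. Each run increases the cost by at most $\lambda^{1-j}$. The number of runs is at most one more than the number of original paths of level below $j$. So the total increase is at most $2\lambda^{-k}+2S$. We end with at most five $k$-small paths, which proves (6.1).

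By (6.1) and $2\rho_k\le\rho_{k+1}\le L\rho_k$, the identity between $(X,\rho_k)$ and $(X,\lambda^kd)$ is uniformly continuous in both directions, uniformly in $k$. In particular, $d$ is a proper doubling metric that induces the given topology. The closed vertex stars of the triangulations are PL balls from a finite list, so they give the embeddings required in Lemma 2.1. This proves the topological assertions.

Give the elements of $V_k$ equal masses $\nu_k\asymp\lambda^{-Qk}$, chosen so that each vertex has the total mass of its children. The images of all descendants of $v\in V_k$ lie within $C\lambda^{-k}$ of $\iota_kv$. Hence the measures $\nu_k\sum_v\delta_{\iota_kv}$ converge weakly to a measure $\mu$. By (S1), (S2) and (6.1), this measure is Ahlfors $Q$-regular.

### The Poincaré inequality

Fix $j$ and a function $u:V_j\to\mathbb R$. Let $|\nabla u|(x)$ be the largest difference of $u$ across an edge at $x$. For $v\in V_k$ with $k\le j$, let $E(v)\subset V_j$ be its set of descendants.

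Let $k<j$ and $x\in V_j$. Let $(v',t)$ be the ancestor of $x$ in $V_{k+1}$, and let $a$ be its ancestor in $\mathcal S_s(V_k)$. Put
$$y(x)=\lambda^{k-j}\varphi(x)-\tau(t)/\lambda.$$
By (R2) and Lemma 4.1(1),
$$|y(x)-\varphi(a)/s|\le2b/\lambda+C_1/s\le\tfrac1{10}.\tag{6.2}$$
Here $C_1$ depends only on $N$. The last inequality holds if $s\ge100$ is chosen large in terms of $N$, and $m$ is large. This fixes $s$. Define
$$Z(v)=\{x\in E(v):y(x)-\varphi(v)\in[\tfrac14,\tfrac34]^N\}.$$
By (6.2), $|Z(v)|\ge4^{-N}|E(v)|$. For $k=j$, put $Z(v)=\{v\}$.

Let $v\to w$ be an $i$-edge of $V_k$. Choose a steering that uses it. Extend it to all finer levels as in Section 4, with trivial action on each factor $T$. Follow $x\in Z(v)$ for $\lambda^{j-k}$ steps of $\sigma_i$. The coordinate $t$ stays fixed, so $y$ moves along the straight segment from $y(x)$ to $y(x)+e_i$.

The level-$k$ ancestor has $\varphi$-value $\lfloor\varphi(a)/s\rfloor$. By (6.2), this value is always $\varphi(v)$ or $\varphi(v)+e_i$, and it ends at the latter. The ancestor moves only by the chosen steering, so it stays in $\{v,w\}$ and ends at $w$. The same argument applies backwards. Thus $\sigma_i^{\lambda^{j-k}}$ is a bijection from $Z(v)$ to $Z(w)$, and
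$$|E(v)|\,|u_{Z(v)}-u_{Z(w)}|\le4^N\lambda^{j-k}\sum_{E(v)\cup E(w)}|\nabla u|.\tag{6.3}$$

Put $O(v)=\sum_{E(v)}|u-u_{Z(v)}|$. For every constant $c$ we have $O(v)\le(1+4^N)\sum_{E(v)}|u-c|$. Take $c=u_{Z(w_0)}$ for one child $w_0$ of $v$. By (R4), any two children are joined by a path of bounded length. So (6.3) gives
$$O(v)\le(1+4^N)\sum_{w\text{ child of }v}O(w)+C\lambda^{j-k}\sum_{x\text{ near }v}|\nabla u|(x),$$
where "near" means $d(\iota_jx,\iota_kv)\le C\lambda^{-k}$.

At each level these neighbourhoods have bounded overlap. Also, $O$ vanishes at level $j$, and we may assume $\lambda>2(1+4^N)$. Iterating, and enlarging the constant in "near", we get
$$O(v)\le C\lambda^{j-k}\sum_{x\text{ near }v}|\nabla u|(x).$$

A ball of radius $r\asymp\lambda^{-k}$ meets the images of boundedly many sets $E(v)$ with $v\in V_k$. Their means can be compared using (R4) and (6.3). Now let $u$ be Lipschitz on $X$, apply these estimates to $u\circ\iota_j$, and let $j\to\infty$. We obtain
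$$\int_B|u-u_B|\,d\mu\le Cr\int_{CB}\operatorname{lip}_au\,d\mu,\qquad\operatorname{lip}_au(x)=\lim_{\epsilon\to0}\operatorname{Lip}(u|_{B(x,\epsilon)}).$$

We use density in energy [EB]: for $1\le p<\infty$, each Sobolev function $u$ is an $L^p$-limit of Lipschitz functions $u_l$ such that $\operatorname{lip}_au_l$ converges in $L^p$ to the minimal weak upper gradient of $u$. After a cutoff, this lets us replace $\operatorname{lip}_au$ by any upper gradient. So $X$ satisfies a $(1,1)$-Poincaré inequality.

### The analytic dimension

*Lower bound.* Given $x\in X$ and $k$, choose $v\in V_k$ with $\rho_k(x,\iota_kv)\le D$. For a positive integer $l$, put $x'=\iota_k(\sigma_i^lv)$. Then
$$d(x,x')\le Cl\lambda^{-k},\qquad|\Phi(x')-\Phi(x)-l\lambda^{-k}e_i|\le C\lambda^{-k}.$$
Fix $l$ large and let $k\to\infty$. For every $\xi\ne0$, the function $\xi\cdot\Phi$ then has positive pointwise Lipschitz constant at $x$. Thus $d\Phi$ has rank $N$ almost everywhere in every chart.

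*Upper bound.* Fix an integer $j$ with $2^j>2\lambda^4$. Consider a path of $d$-length $\ell>0$ and diameter at least $\ell/2$. Let $k$ be the largest integer with $\ell<(2\lambda)^j\lambda^{-k-3}$. By (6.1), the path splits into $(2\lambda)^j$ arcs of $\rho_k$-diameter at most $b$.

Suppose $\operatorname{osc}\Phi\le\lambda^{-k}$ on the path. Applying (∗) $j$ times shows that the path is $(k-j)$-small. Its diameter is then at most $\lambda^{j-k}\le2^{-j}\lambda^4\ell<\ell/2$, a contradiction. So $\operatorname{osc}\Phi\ge c\ell$, with $c>0$ fixed. It follows that every Lipschitz curve $\gamma$ satisfies
$$|(\Phi\circ\gamma)'|\ge c\,|\gamma'|\quad\text{almost everywhere}.\tag{6.4}$$

Suppose a chart $(U,\psi)$ has dimension greater than $N$. Then $d\Phi$ has a kernel. Given $\eta>0$, we can therefore find a cone and a set $U'\subset U$ of positive measure on which $|d\Phi(w)|\le\eta|w|$ for all $w$ in the cone.

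By Bate [Ba, Section 9], the measure on a chart has an Alberti representation in the direction of any cone. In particular, some curve fragment $\gamma$ meets $U'$ in positive length, with $(\psi\circ\gamma)'$ nonzero and in our cone. PI spaces are quasiconvex [Ch], so $\gamma$ extends to a Lipschitz curve. For $\eta<c/\operatorname{Lip}\psi$, this contradicts (6.4). Hence every chart has dimension $N$. ∎

## 7. Proof of Theorem C

**Lemma 7.1.** *Let $X$ be as in Theorem C and let $\phi:X\to\mathbb R^2$ be Lipschitz. Let $E$ be the set of points $x$ for which there are Lipschitz curves $\gamma,\tilde\gamma:[-1,1]\to X$ with $\gamma(0)=\tilde\gamma(0)=x$, such that $(\phi\circ\gamma)'(0)$ and $(\phi\circ\tilde\gamma)'(0)$ exist and are linearly independent. Then $E$ is covered by countably many analytic sets on which $\phi$ is bi-Lipschitz.*

*Proof.* The statement is local, so we may identify $X$ topologically with a subset of the plane. Fix closed cones $C_1,C_2,C_3\subset\mathbb R^2$ that pairwise meet only at $0$, and fix $r>0$. Let $\mathcal T$ be the space of triples of $1$-Lipschitz curves $\gamma_i:[0,r]\to X$ with a common origin $x$, such that
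$$\phi(\gamma_i(t))-\phi(x)\in C_i,\qquad|\phi(\gamma_i(t))-\phi(x)|\ge rt.$$
Countably many choices of the cones and of $r$ account for all points of $E$. The space $\mathcal T$ is Polish. Its elements are embeddings of the tripod $Y$ with three legs $[0,r]$.

Let $\Omega\subset Y\times Y$ be the union of the six products of two different closed legs. It is a disc, and exchanging the factors acts antipodally on its boundary. For $\gamma^0\in\mathcal T$, the planar map $(a,a')\mapsto\gamma^0(a)-\gamma^0(a')$ is odd and nowhere zero on $\partial\Omega$. So its winding number is odd. If $\gamma$ and $\tilde\gamma$ are close to $\gamma^0$, the map $\gamma(a)-\tilde\gamma(a')$ has the same winding number, and hence has a zero in $\Omega$.

Thus $\gamma_i(t)=\tilde\gamma_j(t')$ for some $i\ne j$. Call this point $z$, and let $x$ and $\tilde x$ be the two origins. Since the cones are separated,
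$$|\phi(x)-\phi(\tilde x)|\ge c\big(|\phi(z)-\phi(x)|+|\phi(z)-\phi(\tilde x)|\big)\ge cr(t+t')\ge cr\,d(x,\tilde x).$$
Cover $\mathcal T$ by countably many such neighbourhoods, and take their sets of origins. ∎

Write $|Du|$ for the minimal $p$-weak upper gradient. A Lipschitz map $\phi:X\to\mathbb R^k$ is *$p$-independent* on $U$ if the infimum of $|D(\xi\cdot\phi)|$ over a countable dense set of unit vectors $\xi$ is positive almost everywhere on $U$. A $p$-weak chart is a set of positive measure with such a map, where $k$ is maximal on every subset of positive measure. We use two results from [ES].

- If $\phi$ is $p$-independent on $U$ and $\mu(U)>0$, then $k\le\dim_HU$ and $\phi_*(\mu|_U)\ll\mathcal L^k$ (Proposition 4.13 and its proof).
- If charts cover $X$, then Sobolev functions have unique differentials along $p$-almost every curve, and $|Du|$ is a pointwise norm of $du$. The Sobolev space is then reflexive. For $p=2$, it is a Hilbert space exactly when the pointwise norms are Euclidean almost everywhere (Corollary 6.7).

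**Proof of (1).** Let $\phi:X\to\mathbb R^2$ be $p$-independent on $U$. Define $g_\xi(x)$ as the supremum of $|\xi\cdot(\phi\circ\gamma)'(0)|$ over all $1$-Lipschitz curves $\gamma:[-1,1]\to X$ with $\gamma(0)=x$ for which the derivative exists. Its superlevel sets are analytic, so $g_\xi$ is measurable. Every Borel majorant of $g_\xi$ is an upper gradient of $\xi\cdot\phi$. Hence $g_\xi\ge|D(\xi\cdot\phi)|$ almost everywhere.

Since $g_\xi(x)$ is Lipschitz in $\xi$, almost every $x\in U$ satisfies $g_\xi(x)>0$ for all $\xi\neq0$. Such points belong to the set $E$ of Lemma 7.1. So, up to a null set, $U$ is a countable union of compact sets on which $\phi$ is bi-Lipschitz.

These compact sets have Hausdorff dimension at most $2$. Applying this to the first two coordinates of any $p$-independent map shows that its target has dimension at most $2$. Every set of positive measure therefore contains a chart, and (1) follows by exhaustion.

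**Proof of (2).** Rectifiability was just proved, and $\mu|_U\ll\mathcal H^2$ follows from $\phi_*(\mu|_U)\ll\mathcal L^2$. Let $K$ be one of the compact pieces and put $\alpha=(\phi|_K)^{-1}$. For $\mu$-almost every $x\in K$, the map $\alpha$ has a metric differential $s_x$ at $\phi(x)$ [Ki]. This is the approximate tangent norm.

If $u$ is Lipschitz, its chart differential on $K$ is the Euclidean differential of $u\circ\alpha$, by the chain rule and uniqueness. Hence $s^*(du)\le\operatorname{lip}_au$, where $s^*$ is the dual norm. Along $p$-almost every curve, we have $|\gamma'|=s((\phi\circ\gamma)')$ almost everywhere on $\gamma^{-1}(K)$. Thus
$$|Du|\le s^*(du)\le\operatorname{lip}_au\quad\text{almost everywhere on }K.$$

We finish with a relaxation argument, as in [LS]. Let $u$ be Lipschitz with bounded support. Choose Lipschitz functions $u_l\to u$ with $\operatorname{lip}_au_l\to|Du|$ in $L^p$. By reflexivity and Mazur's lemma, convex combinations of the tails of this sequence converge to $u$ in the Sobolev norm. Passing to the limit gives $s^*(du)\le|Du|$ on $K$. So equality holds. Applying this to cutoffs of the functions $\xi\cdot\phi$ identifies the two norms.

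**Proof of (3).** Norms in dimension at most $1$ are Euclidean, so the first assertion follows from (1) and (2).

Conversely, let $X$ be a universally infinitesimally Hilbertian length space. Let $\alpha:K\to X$ be $L$-bi-Lipschitz, where $K\subset[0,1]^2$ is compact and has positive measure. The restriction of $\alpha$ to each horizontal or vertical slice extends to a $2L$-Lipschitz curve on $[0,1]$. Choose these extensions measurably, using the Jankov–von Neumann theorem. They define two maps $[0,1]^2\to X$. Let $\mu$ be the sum of the two images of Lebesgue measure.

A curve family of zero $2$-modulus for $\mu$ contains almost none of these curves. So if $\phi$ is a Lipschitz extension of $\alpha^{-1}$, then
$$|D(\xi\cdot\phi)|\ge\frac{\max(|\xi_1|,|\xi_2|)}{2L}$$
almost everywhere with respect to $\alpha_*\mathcal L^2\le\mu$. By (1), $\phi$ is a chart on a set of full $\alpha_*\mathcal L^2$-measure. Its pointwise norms are Euclidean by hypothesis. By (2), the approximate tangents of $\alpha(K)$ are Euclidean almost everywhere. Every countably $2$-rectifiable set is covered, up to an $\mathcal H^2$-null set, by countably many such images [Ki]. ∎

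## References

[AK] L. Ambrosio, B. Kirchheim, *Rectifiable sets in metric and Banach spaces*, Math. Ann. 318 (2000).

[Ba] D. Bate, *Structure of measures in Lipschitz differentiability spaces*, J. Amer. Math. Soc. 28 (2015).

[Br] M. Brown, *The monotone union of open $n$-cells is an open $n$-cell*, Proc. Amer. Math. Soc. 12 (1961).

[Ch] J. Cheeger, *Differentiability of Lipschitz functions on metric measure spaces*, Geom. Funct. Anal. 9 (1999).

[DE] G. C. David, S. Eriksson-Bique, *Analytically one-dimensional planes and the combinatorial Loewner property*, preprint.

[DK] G. C. David, B. Kleiner, *Rectifiability of planes and Alberti representations*, arXiv:1611.05284.

[EB] S. Eriksson-Bique, *Density of Lipschitz functions in energy*, Calc. Var. Partial Differential Equations 62 (2023).

[EG] H. Edelsbrunner, D. Grayson, *Edgewise subdivision of a simplex*, Discrete Comput. Geom. 24 (2000).

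[EL] S. Eriksson-Bique, E. Le Donne, *Non-smooth sub-Riemannian manifolds with non-integer dimension and a Poincaré inequality*, arXiv:2610.17863.

[EM] S. Eriksson-Bique, M. Murugan, *Martingale and analytic dimensions*, arXiv:2609.38583.

[ES] S. Eriksson-Bique, E. Soultanis, *Curvewise characterizations of minimal upper gradients and the construction of a Sobolev differential*, Anal. PDE 17 (2024).

[FO] S. Ferry, B. Okun, *Approximating topological metrics by Riemannian metrics*, Proc. Amer. Math. Soc. 123 (1995).

[Ki] B. Kirchheim, *Rectifiable metric spaces: local structure and regularity of the Hausdorff measure*, Proc. Amer. Math. Soc. 121 (1994).

[KS] B. Kleiner, A. Schioppa, *PI spaces with analytic dimension 1 and arbitrary topological dimension*, arXiv:1504.06646.

[La] T. Laakso, *Ahlfors $Q$-regular spaces with arbitrary $Q>1$ admitting weak Poincaré inequality*, Geom. Funct. Anal. 10 (2000).

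[LS] A. Lytchak, E. Soultanis, *Infinitesimally Euclidean metric surfaces*, arXiv:2610.24626.

[Mo] R. L. Moore, *Concerning triods in the plane and the junction points of plane continua*, Proc. Nat. Acad. Sci. USA 14 (1928).

[RS] C. Rourke, B. Sanderson, *Introduction to Piecewise-Linear Topology*, Springer, 1972.

[Wa] J. Walsh, *Monotone and open mappings on manifolds. I*, Trans. Amer. Math. Soc. 209 (1975).
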